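\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\g}{\mathfrak g}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Formal equivalence of real algebraic CR manifolds]
{Formal equivalence of real algebraic CR manifolds and first integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
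Formally equivalent germs of real algebraic generic submanifolds of codimension at most
two are algebraically equivalent. In every higher codimension, beginning in $\C^4$, there
are such germs that are formally but not biholomorphically equivalent.
\end{abstract}

\maketitle

\section{Introduction}

We compare the formal and the holomorphic classification of real algebraic CR
submanifolds, at points where they need not be minimal.

A power series is {\it algebraic} if it is algebraic over the ring of polynomials; such a
series converges. A germ $(M,0)$ of a real analytic submanifold of $\C^N$ is {\it real
algebraic} if it has algebraic defining functions, or equivalently, if it lies in a real
algebraic set of the same dimension. It is {\it generic of type $(n,d)$} if it has
codimension $d$ and CR dimension $n=N-d$. Two germs are {\it formally}, {\it
biholomorphically} or {\it algebraically equivalent} if one is sent onto the other by an
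invertible map given by formal, convergent or algebraic power series in $Z\in\C^N$.

For real analytic generic submanifolds, formal equivalence implies biholomorphic
equivalence at minimal points (Baouendi, Mir and Rothschild \cite{BMR}) and at points in
general position (Baouendi, Rothschild and Zaitsev \cite{BRZ}). Kossovskiy and Shafikov
\cite{KS} showed that the implication fails at nonminimal points, for every type $(n,d)$
with $n,d\ge1$. Their examples are built from solutions of irregular linear differential
equations, and it is natural to ask whether the implication survives for real algebraic
manifolds; see \cite{Mi2} for a survey of this circle of problems. Kossovskiy, Lamel and
Stolovitch \cite{KLS}, confirming a conjecture of Mir, proved that it does for
hypersurfaces in $\C^2$. To our knowledge the general question has remained open, and no
algebraic counterexample was known in any dimension. We answer it for all types.

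\begin{theorem}\label{t.1}
Let $n,d\ge1$.
\begin{itemize}
\item[(a)] If $d\le2$, then any two formally equivalent germs of real algebraic generic
submanifolds of type $(n,d)$ are algebraically equivalent.
\item[(b)] If $d\ge3$, then there exist two germs of real algebraic generic submanifolds
of type $(n,d)$ that are formally equivalent but not biholomorphically equivalent.
\end{itemize}
\end{theorem}

So the first counterexample occurs in $\C^4$. The number that governs the problem is the
codimension $e(M)$ in $M$ of the CR orbits of points in general position. The orbit of
the origin itself may be much smaller. Part (a) follows from an approximation theorem
with an arbitrary algebraic target.

\begin{theorem}\label{t.2}
Let $(M,0)\subset\C^N$ be a germ of a real algebraic generic submanifold with
$e(M)\le1$, and let $M'\subset\C^{N'}$ be a real algebraic set. If a formal map
$H:(\C^N,0)\to(\C^{N'},0)$ sends $M$ into $M'$, then for every $\kappa$ there is an
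algebraic holomorphic map that sends $M$ into $M'$ and has the same $\kappa$-jet as $H$.
\end{theorem}

Our examples in $\C^4$ have $e=2$, so the hypothesis is sharp. Approximation of formal
maps by convergent ones was obtained by Meylan, Mir and Zaitsev \cite{MMZ} when $M$ is
minimal at the origin, and by Mir \cite{Mi3} when all orbits have the same codimension,
at most one. Approximation of holomorphic maps by algebraic ones for orbits of constant
dimension is due to Mir \cite{Mi1}. In Theorem~\ref{t.2} the dimension of the orbits may
jump at the origin. We do not study here the separate question of holomorphic versus
algebraic equivalence, for which Rond \cite{Ro} gave a counterexample at a CR singular
point.

Our use of a line when $e(M)=1$ comes from the work of Shafikov and Sukhov \cite{SS} on singular Levi-flat
hypersurfaces. They observe that the Segre family of such a hypersurface is
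one-dimensional and can be parametrized by a complex line. This gives a first integral,
and elimination of the parameter gives a differential equation that makes sense at the
singular point. We study the singular foliation by CR orbits, with
chains of Segre varieties in place of Segre varieties. Elimination of the parameters of a
chain reduces the mapping problem to the field of formal first integrals. If $e(M)=1$,
then $M$ lies in a singular Levi-flat hypersurface, and this field is controlled by a
line in the nondicritical case and is algebraic in the dicritical case. The passage from
there to Theorem~\ref{t.2} follows the scheme of \cite{MMZ,LM,Mi1}.

For part (b) we prescribe two rational first integrals
and form the differential equation that they satisfy. Its leaves through the origin are
parametrized by a cuspidal curve in a surface, which has the same kind of neighbourhood
as the elliptic curve in a well-known example of Serre \cite[Ch.~VI]{Ha}. A
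Mittag-Leffler problem near this curve has a formal solution, while Legendre's relation
forbids a convergent one.

\section{Background: CR orbits and Segre varieties}

\subsection{Complexification}
Let $(M,0)$ be real algebraic and generic of type $(n,d)$. In suitable linear coordinates
$Z=(z,w)\in\C^n\times\C^d$ it is given by $w=\Theta(z,\bar z,\bar w)$ with $\Theta$
algebraic. Writing $\zeta=(\chi,\tau)$ in place of $\bar Z$, we obtain the
complexification $\M=\{w=\Theta(z,\chi,\tau)\}$. It has two algebraic coordinate systems,
$(Z,\chi)$ and $(\zeta,z)$. A formal map $H$ {\it sends $M$ into $M'$} if
$P(H(Z),\bar H(\zeta))=0$ in $\C[[\M]]$ for every defining function $P(Z',\bar Z')$ of
$M'$.

Let $\LL$ be the field of fractions of $\C[[\M]]$. It contains the fields of fractions
$\LL_1$ of $\C[[Z]]$, $\LL_2$ of $\C[[\zeta]]$, and $\A$ of the ring of algebraic power
series on $\M$. The conjugation $h^*(Z,\zeta)=\bar h(\zeta,Z)$ preserves $\A$ and
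exchanges $\LL_1$ and $\LL_2$.

\subsection{Chains of Segre varieties}
Let $V_j=\partial/\partial\chi_j$ in the coordinates $(Z,\chi)$, and let
$\bar V_j=\partial/\partial z_j$ in the coordinates $(\zeta,z)$. The integral manifolds
of these two families are copies of the Segre varieties of $M$ and of their conjugates.
The constants in $\LL$ of $V_1,\dots,V_n$ form the field $\LL_1$, and those of
$\bar V_1,\dots,\bar V_n$ form $\LL_2$. Let $\g$ be the Lie algebra generated by all
these fields. Its generic rank is $\nu=\dim\M-e(M)$; in particular, $e(M)$ is a formal
invariant. The constants of $\g$ form the field
$$
\K=\LL_1\cap\LL_2
$$
of {\it formal meromorphic first integrals} of $M$.

The flow of each $V_j$ or $\bar V_j$ is a translation in an algebraic coordinate system.
A composition $S(t,m)$ of finitely many such flows, with times $t=(t_1,\dots,t_\mu)$ and
initial point $m\in\M$, is therefore an algebraic map with $S(0,m)=m$. We call it a {\it
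Segre chain}. Near a point where $\g$ has rank $\nu$, chains stay in the leaves of $\g$,
and some chain has rank $\nu$ in $t$ (Chow's theorem; cf.\ \cite[\S2.2]{BER}). We fix
such a chain. If $W_1,\dots,W_\nu\in\g$ are generically independent, then
\begin{equation}\label{e.chain}
\frac{\partial}{\partial t_i}(h\circ S)=\sum_{l=1}^\nu \mu_{il}\,(W_lh)\circ S,
\qquad h\in\LL,
\end{equation}
where $(\mu_{il})$ is a meromorphic matrix of generic rank $\nu$. Since $S$ is a
submersion, $h\mapsto h\circ S$ embeds $\LL$ in the field of fractions of $\C[[t,m]]$.

\subsection{Two algebraic tools}
The first is the classical Wronskian criterion.

\begin{lemma}\label{l.wr}
Let $\mathcal D$ be a set of derivations of a field $K$, with field of constants $C$, and
let $u=(u_1,\dots,u_q)\in K^q$. Suppose that a nonzero vector $c$, with entries in some
extension of $K$, satisfies $c\cdot\delta u=0$ for all products $\delta$ of elements of
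$\mathcal D$, including the empty product. Then the $u_i$ are linearly dependent over
$C$. In particular, $K$ is linearly disjoint over $C$ from the constants of any
differential extension.
\end{lemma}

\begin{proof}
The vectors $\delta u$ do not span $K^q$. Their annihilator in $K^q$ is nonzero and
stable under $\mathcal D$. Take in it a vector with the smallest number of nonzero
entries, one of them equal to $1$. Its derivatives have fewer nonzero entries, so they
vanish.
\end{proof}

The second is the nested form of Artin's approximation theorem, due to Popescu
\cite{Po}; see also \cite[\S2.1]{Mi1}.

\begin{theorem}\label{t.nest}
Consider finitely many polynomial equations whose coefficients are real algebraic power
series in $(t,x)$. Suppose that they have a solution $(a(t),b(t,x))$ in real formal power
series. Then they have solutions of the same form in real algebraic power series,
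agreeing with the given one to any prescribed order.
\end{theorem}

\section{First integrals}

\subsection{Elimination of the Segre parameters}
Choose $\nu$ of the coordinates on $\M$, say $y=(y_1,\dots,y_\nu)$, with
$\det(W_ly_i)\ne0$. They are algebraically independent over $\K$, as one sees by
differentiating a relation of least degree.

\begin{lemma}\label{l.elim}
Let $K$ be $\A$ or $\LL$, and let $h\in K$. If $h\circ S$ is algebraic over $K(t)$, then
$h$ is algebraic over $(K\cap\K)(y)$.
\end{lemma}

\begin{proof}
The $\nu+1$ functions $h\circ S$, $y_i\circ S$ are algebraic over $K(t)$. By
\eqref{e.chain}, their Jacobian matrix in $t$ has rank $\nu$. Hence they are
algebraically dependent over $K$. This means that $\sum c_i\,(u_i\circ S)=0$, where the
$u_i$ are distinct monomials in $(h,y)$, and the $c_i$ are independent of $t$ and not all
zero. Differentiating in $t$ and using \eqref{e.chain}, we get
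$\sum c_i\,(W_lu_i)\circ S=0$ for every $l$. The step can be repeated, so
Lemma~\ref{l.wr} applies to the extension given by $u\mapsto u\circ S$. Thus $(h,y)$ is
algebraically dependent over $K\cap\K$, while $y$ is not.
\end{proof}

The lemma applies to every $h\in\A$. Therefore
\begin{equation}\label{e.trdeg}
\operatorname{tr.deg}_\C(\A\cap\K)=\dim\M-\nu=e(M).
\end{equation}
The next statement says that functions of $Z$ and functions of $\zeta$ can be related on
$\M$ only through first integrals.

\begin{prop}\label{p.disj}
The fields $\A\LL_1$ and $\A\LL_2$ are linearly disjoint over their intersection $\E$,
and $\E$ is algebraic over $\A\K$.
\end{prop}

\begin{proof}
The $V_j$ preserve $\A\LL_2$. By Lemma~\ref{l.wr}, $\LL_1$ and $\A\LL_2$ are linearly
disjoint over $\E_1=\LL_1\cap\A\LL_2$. Hence $\A\LL_1$ and $\A\LL_2$ are linearly
disjoint over $\A\E_1$, and so $\E=\A\E_1$. By symmetry $\E=\A\E_2$, where
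$\E_2=\LL_2\cap\A\LL_1$.

The flows of the $V_j$ fix $\E_1$, and those of the $\bar V_j$ fix $\E_2$. So the
composition of $h\in\E$ with one flow is a rational expression in algebraic functions of
$(t,m)$ and elements of $\E$. By induction on the number of flows, the same holds for
$h\circ S$. Now apply Lemma~\ref{l.elim} with $K=\LL$.
\end{proof}

\subsection{Orbits of codimension one}
If $e(M)=0$, then $\K=\C$. Let $e(M)=1$. By \eqref{e.trdeg} there is a nonconstant
$\varphi\in\A\cap\K$. Replacing it by $\varphi+\varphi^*$ or $i(\varphi-\varphi^*)$, we
may assume that $\varphi=\varphi^*$. Thus $\varphi(Z)$ is an algebraic meromorphic germ,
and $M$ lies in the Levi-flat hypersurface $\{\im\varphi=0\}$ (cf.\ \cite{Le} for
submanifolds of codimension two). Every $h\in\K$ satisfies $dh\wedge d\varphi=0$.

We are in the {\it nondicritical} case if $\varphi$ or $1/\varphi$ is holomorphic at the
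origin. We then normalize $\varphi$ to be holomorphic with $\varphi(0)=0$. Otherwise we
are in the {\it dicritical} case. The following is a variant of results of Mattei and
Moussu \cite{MM} and of Cerveau and Mattei \cite{CM}.

\begin{prop}\label{p.K}
The field $\K$ is algebraic over $\C((\varphi))$ in the nondicritical case, and over
$\C(\varphi)$ in the dicritical case.
\end{prop}

\begin{proof}
Let $h\in\K$. In the nondicritical case choose linear coordinates $(s,Z')$ so that
neither $\varphi$ nor the denominator of $h$ vanishes identically on the line
$\{Z'=0\}$. The field $\C((s))$ is finite over $\C((\varphi(s,0)))$. So there is a
nonzero polynomial $R$ over $\C((\varphi))$ such that $h_1=R(h)$ vanishes on the line.
View $h_1$ in $\C((s))[[Z']]$, where $\varphi_s$ is a unit. We have
$$
\frac{\partial h_1}{\partial Z'_j}=\frac{\varphi_{Z'_j}}{\varphi_s}\,
\frac{\partial h_1}{\partial s}.
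$$
If $h_1$ had finite order $o\ge1$ in $Z'$, the left side would have order $o-1$ for some
$j$, and the right side order at least $o$. Hence $h_1=0$.

In the dicritical case regard $\varphi$ as a rational function on an \'etale
neighbourhood of the origin. After finitely many blow-ups, $\varphi$ becomes a morphism
to $\PP^1$ and the fibre over the origin becomes a connected divisor. If $\varphi$ were
constant on this fibre, $\varphi$ or $1/\varphi$ would be bounded near the origin. So
$\varphi$ is nonconstant on some component $\Delta$ of the fibre. Expansion along
$\Delta$ embeds $\LL_1$ in $\C(\Delta)((x))$. Replacing $h$ by $1/h$ if necessary, assume
that $h\in\C(\Delta)[[x]]$. The values $h_0,\varphi_0\in\C(\Delta)$ at $x=0$ satisfy
$dh_0\wedge d\varphi_0=0$. Hence $R(\varphi_0,h_0)=0$ for a nonzero polynomial $R$, and
$h_1=R(\varphi,h)$ has positive order in $x$. Let $\partial$ be a derivation of
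$\C(\Delta)$ with $\partial\varphi_0\ne0$. Comparing orders in
$\partial\varphi\cdot\partial_xh_1=\partial_x\varphi\cdot\partial h_1$ gives $h_1=0$.
\end{proof}

\section{Proof of Theorem~\ref{t.2} and of Theorem~\ref{t.1}, Case $(a)$}

Put $\F=\C((\varphi))$ if $e(M)=1$ and we are in the nondicritical case, and $\F=\C$
otherwise. By Propositions \ref{p.disj} and \ref{p.K}, $\E$ is algebraic over $\A\F$.
When $\F=\C$, the variable $t$ and the series $a$ below are to be omitted.

\subsection{Equations for the map}
Order the components of $H$ so that $H'=(H_1,\dots,H_r)$ is a transcendence basis of
$\F(Z,H)$ over $\F(Z)$. Since $\chi$ is algebraically independent over $\LL_1$, the tuple
$H'$ remains independent over $\F(Z,\chi)$, and hence over the algebraic extensions
$\A\F$ and $\E$. By linear disjointness it is independent over $\A\LL_2$. The conjugate
tuple $\bar H'(\zeta)$ lies in $\LL_2$ and is independent over $\A\F$. Thus
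$(H',\bar H')$ is algebraically independent over $\A\F$.

For $j>r$, clear denominators in the minimal polynomial of $H_j$ and split its
coefficients into real and imaginary parts. We obtain a finite tuple $a$ of series in
$\R[[t]]$ and complex polynomials $f_j(Z,A,X',X_j)$ such that
$$
f_j(Z,a(\varphi),H',H_j)=0,\qquad
\frac{\partial f_j}{\partial X_j}(Z,a(\varphi),H',H_j)\ne0 .
$$
Let $a'$ be a part of $a$ that is a transcendence basis of $\R(t,a)$ over $\R(t)$. Every
other entry $a_i$ is a simple root of a real polynomial equation $g_i(t,a',a_i)=0$. The
field $\A\cap\K$ is algebraic over $\C(\varphi)$, and $\A$ and $\K$ are linearly disjoint
over it by Lemma~\ref{l.wr}. So $a'(\varphi)$ is algebraically independent over $\A$, and
therefore so is $(a'(\varphi),H',\bar H')$.

Let $\mathfrak p\subset\A[A,X,Y]$ be the prime ideal of polynomials that vanish at
$(a(\varphi),H,\bar H)$. Let $\mathfrak q\subset\mathfrak p$ be generated by
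$$
g_i(\varphi,A',A_i),\qquad f_j(Z,A,X',X_j),\qquad \bar f_j(\zeta,A,Y',Y_j).
$$
The number of these generators equals the height of $\mathfrak p$. Their Jacobian in the
variables other than $A',X',Y'$ is triangular and invertible modulo $\mathfrak p$. Hence
they generate the maximal ideal of the localization at $\mathfrak p$. The finitely many
defining polynomials $P(X,Y)$ of $M'$ lie in $\mathfrak p$. So there is
$R\notin\mathfrak p$ such that
\begin{equation}\label{e.RP}
RP\in\mathfrak q\quad\text{for all these }P .
\end{equation}
We may assume that the coefficients of $R$ are power series.

\subsection{Approximation}
There are formal series $b_j(t,Z)$ such that
$$
g_i(t,a'(t),a_i(t))=0,\qquad f_j(Z,a(t),H',H_j)=(t-\varphi(Z))\,b_j .
$$
Separate the real and imaginary parts of all coefficients, and apply
Theorem~\ref{t.nest}, with $a$ depending on $t$ alone and $H,b_j$ allowed to depend on
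$(t,Z)$. Then substitute $t=\varphi(Z)$. We get real algebraic series $a^\kappa(t)$ and
an algebraic map $H^\kappa(Z)$ that agree with $a$ and $H$ to order $\kappa$ and satisfy
the equations $g_i=0$ and $f_j=0$. Since $a^\kappa(\varphi)^*=a^\kappa(\varphi)$, the
conjugate equations hold as well. So $\mathfrak q$ vanishes at
$(a^\kappa(\varphi),H^\kappa,\bar H^\kappa)$. For large $\kappa$ the polynomial $R$ does
not vanish there, and \eqref{e.RP} gives $P(H^\kappa,\bar H^\kappa)=0$ on $\M$.
Theorem~\ref{t.2} is proved.

\subsection{Equivalences}
Let $H$ be a formal equivalence between $M$ and $M'$, and let $d\le2$. If $e(M)=d$, then
$e(M')=d$, and both germs are Levi-flat. They are then algebraically equivalent to
$\C^n\times\R^d$, see \cite[Lemma 3.4.1]{BER}.

Otherwise $e(M)\le1$, and we apply Theorem~\ref{t.2} with the Zariski closure of $M'$ as
the target. For $\kappa\ge1$ the map $H^\kappa$ is invertible. Hence
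$(H^\kappa,\bar H^\kappa)$ sends $\M$ onto one of the finitely many local irreducible
components of the complexification of this closure. That component is tangent to $\M'$
to order $\kappa$, so it is $\M'$ for large $\kappa$. This proves Theorem~\ref{t.1}(a).

\section{Proof of Theorem~\ref{t.1}, Case $(b)$}

\subsection{From first integrals to a differential equation}
Let $w=(x,s,u)\in\C^3$ and $\ell=x-s$. Define
\begin{equation}\label{e.pqg}
p=\frac{s^2+\ell^6}{x^2},\qquad q=\frac{s^3+\ell^6u}{x^3},\qquad
g=\frac{s^4(3s-2u)}{\ell}.
\end{equation}
The functions $p$ and $q$ will be the first integrals. We first move points algebraically
along their level curves.

\begin{lemma}\label{l.psi}
There are a map $\Psi(\tau,w)$ and a function $c(\tau,w)$, given by algebraic power
series with real coefficients, such that
$$
\Psi(0,w)=w,\qquad p\circ\Psi=p,\qquad q\circ\Psi=q,\qquad g\circ\Psi-g=c .
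$$
The vector field $D=\partial_\tau\Psi(0,\cdot)$ has a component of order $10$ at the
origin.
\end{lemma}

\begin{proof}
Let $P=s^2+\ell^6$, $J=\partial P/\partial s=2s-6\ell^5$ and $\lambda=1+\tau J^2\ell^7$.
We look for $\Psi=(x',s',u')$ with $x'=\lambda x$ and $s'=s+\tau J\ell^7\beta$. After
division by $\tau J^2\ell^7$, the equation $P(x',s')=\lambda^2P(x,s)$ takes the form
$$
\beta+xP_x-2P+\tau R(\tau,\beta,x,s)=0
$$
with a real polynomial $R$. It has an algebraic solution $\beta(\tau,x,s)$ vanishing at
the origin. Then $\ell'=x'-s'$ satisfies $\ell'/\ell\equiv1$ modulo $\tau\ell$. Put
$$
u'=\frac{\lambda^3(s^3+\ell^6u)-s'^3}{\ell'^6}.
$$
The numerator is $\ell^6u$ modulo $\tau\ell^7$. So $u'$ is a power series, and
$\Psi\equiv w$ modulo $\tau\ell$. By construction $\Psi$ preserves $p$ and $q$. The
congruences for $\Psi$ and $\ell'/\ell$ show that $g\circ\Psi-g$ is a power series.
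Finally, $Dx=xJ^2\ell^7$ has order $10$.
\end{proof}

At a generic point $D$ spans the common kernel of $dp$ and $dq$. The function
$\psi=Dg=\partial_\tau c(0,\cdot)$ is holomorphic. Everything will follow from the next
statement, which is proved in \S\S\ref{s.leaves}--\ref{s.div}.

\begin{prop}\label{p.main}
The equation
\begin{equation}\label{e.main}
D\gamma=\psi
\end{equation}
has a solution in $\C[[w]]$, but no solution in $\C\{w\}$.
\end{prop}

\subsection{From the differential equation to CR manifolds}
Let $k=13$. For $\varepsilon=0,1$ define a germ $M_\varepsilon\subset\C_z\times\C^3_w$ by
the parametrization
\begin{equation}\label{e.M}
z=\rho+it+\varepsilon\,c(it^k,a),\qquad w=\Psi(it^k,a),\qquad
(\rho,t,a)\in\R\times\R\times\R^3 .
\end{equation}
This is an algebraic embedding, with tangent space $\C\times\R^3$ at the origin. So
$M_\varepsilon$ is real algebraic and generic of type $(1,3)$.

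\begin{lemma}\label{l.formal}
If \eqref{e.main} has a formal solution, then $M_0$ and $M_1$ are formally equivalent.
\end{lemma}

\begin{proof}
Since $D$ and $\psi$ are real, we may take a solution $\gamma$ with real coefficients and
$\gamma(0)=0$. As $\Psi$ preserves $p$ and $q$, we have
$\partial_\tau\Psi=\mu\cdot D\circ\Psi$ with $\mu$ meromorphic. Hence
$\partial_\tau(\gamma\circ\Psi)=\mu\cdot\psi\circ\Psi=\partial_\tau c$, and so
$\gamma\circ\Psi-\gamma=c$. It follows that $(z,w)\mapsto(z+\gamma(w),w)$ sends the point
of $M_0$ with parameters $(\rho,t,a)$ to the point of $M_1$ with the real parameters
$(\rho+\gamma(a),t,a)$.
\end{proof}

\begin{lemma}\label{l.hol}
If $M_0\times\R^l$ and $M_1\times\R^l$ are biholomorphically equivalent for some
$l\ge0$, then \eqref{e.main} has a convergent solution.
\end{lemma}

\begin{proof}
Include the $l$ additional variables in $w$ and $a$, and let $\Psi$ fix them. It suffices
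to solve \eqref{e.main} in the enlarged set of variables, since the new ones can then be
set equal to zero.

With $y=\im z$, both manifolds have the form $\im w=y^kA(y,\re w)$, where $A(0,\cdot)=D$.
Their Levi forms are therefore $y^{k-2}B$, where $B|_{y=0}$ is a nonzero constant
multiple of $D$. The factor $B$ vanishes to order at most $10$ at the origin, and hence
at all nearby points. Since $k-2=11$, the set $\{t=0\}=\R^{4+l}$ is exactly the set where
the Levi form vanishes to order greater than $10$. So an equivalence $(f,G)$ preserves
this set and has real coefficients.

Let $(\rho',t',a')$ be the parameters of the image of the point with parameters
$(\rho,t,a)$. Then $t'=t\tilde\alpha$ for a unit $\tilde\alpha(\rho,t,a)$, and
\begin{align}
G(\rho+it,\Psi(it^k,a))&=a'+it'^kD(a')+O(t^{2k}),\label{e.G}\\
\im f(\rho+it,\Psi(it^k,a))&=t'+t'^k\psi(a')+O(t^{2k}).\label{e.f}
\end{align}
The coefficient of $t$ in the imaginary part of \eqref{e.G} gives $G_z=0$. So $G=G(w)$ is
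invertible. The real and imaginary parts of \eqref{e.G} now give
$$
a'=G(a)+O(t^{2k}),\qquad DG=\tilde\alpha^k\cdot D\circ G+O(t^k).
$$
Since $D\circ G\not\equiv0$, we get $\tilde\alpha=\alpha(a)+O(t^k)$, where $\alpha$ is a
unit and $DG=\alpha^k\cdot D\circ G$. The coefficient of $t$ in \eqref{e.f} gives
$f_z=\alpha$, that is, $f=\alpha(w)z+\beta(w)$. The coefficient of $t^k$ at $\rho=0$
gives $D\beta=\alpha^k\cdot\psi\circ G$. For $\gamma=\beta\circ G^{-1}$ the chain rule
gives $D\beta=\alpha^k\cdot(D\gamma)\circ G$. Hence $D\gamma=\psi$.
\end{proof}

Given Proposition~\ref{p.main}, Theorem~\ref{t.1}(b) follows. The germs
$M_\varepsilon\times\R^{d-3}\times\C^{n-1}$, $\varepsilon=0,1$, have type $(n,d)$ and are
formally equivalent. Suppose that they are biholomorphically equivalent. Restrict the
equivalence to the graph of a generic linear map $\C^{d+1}\to\C^{n-1}$, and project to
$\C^{d+1}$. This gives an equivalence between $M_0\times\R^{d-3}$ and
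$M_1\times\R^{d-3}$, contrary to Lemma~\ref{l.hol}.

\subsection{The space of leaves}\label{s.leaves}
We glue a germ of a smooth surface $Y$ along a compact curve $C$ from two charts. The
first is a neighbourhood of $\{(\theta^2,\theta^3):|\theta|<1/2\}$ in $\C^2_{p,q}$. The
second is a neighbourhood of $\{|\vartheta|>1/4\}\times\{0\}$ in
$\PP^1_\vartheta\times\C_F$, with $\vartheta=\infty$ included. The transition map is
\begin{equation}\label{e.glue}
\vartheta=\frac qp,\qquad F=\frac{p^3-q^2}{(1-q/p)^6}.
\end{equation}
For $1/4<|\theta|<1/2$ it is locally biholomorphic at $(\theta^2,\theta^3)$ and sends
this point to $(\theta,0)$. The curve $C$ is given by $p^3=q^2$ in the first chart and by
$F=0$ in the second. It is parametrized homeomorphically by $\theta\in\PP^1$, and its
only singularity is an ordinary cusp at $\theta=0$. The curve $\Pi=\{\vartheta=1\}$ meets
$C$ transversally at $\theta=1$.

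Let $\tilde V$ be the blow-up of $\C^3$ along $\{x=s=0\}$. Let $\Lambda\subset\tilde V$
be the fibre over the origin, with coordinate $\theta=s/x\in\PP^1$.

\begin{lemma}\label{l.Phi}
The functions \eqref{e.pqg} define a holomorphic map $\Phi$ from a neighbourhood of
$\Lambda$ to $Y$, whose restriction to $\Lambda$ is the parametrization of $C$ by
$\theta$. Moreover:
\begin{itemize}
\item[(i)] near each point of $\Lambda$ with $\theta\ne0$ there are coordinates
$(1/\vartheta,s,v)$ in which $F=s^3v$;
\item[(ii)] near the point $\theta=1$ of $\Lambda$ the function $g-F/(1-\vartheta)$ is
holomorphic, and near all other points of $\Lambda$ the function $g$ is holomorphic.
\end{itemize}
\end{lemma}

\begin{proof}
In the chart $(\theta,x,u)$ of $\tilde V$,
\begin{equation}\label{e.chart}
p=\theta^2+x^4(1-\theta)^6,\qquad q=\theta^3+x^3(1-\theta)^6u,\qquad
g=\frac{\theta^4x^3(3\theta x-2u)}{1-\theta}.
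\end{equation}
This settles the points with $|\theta|<1/2$. In the chart $(\sigma,s,u)$, where
$\sigma=1/\theta$, put $m=\sigma-1$ and
$$
P_1=1+s^4m^6,\qquad Q_1=1+s^3m^6u,\qquad U=1+s^3m^5(\sigma s-u).
$$
Then $p=P_1/\sigma^2$ and $q=Q_1/\sigma^3$, so that
$$
\frac1\vartheta=\frac{\sigma P_1}{Q_1},\qquad 1-\vartheta=\frac{mU}{\sigma P_1},\qquad
F=\frac{P_1^3-Q_1^2}{m^6}\cdot\frac{P_1^6}{U^6}=s^3v .
$$
Here $v$ is holomorphic and $v\equiv3s-2u$ modulo $ms^3$. This gives (i). Since
$g=s^3(3s-2u)/m$ in this chart, it also gives (ii).
\end{proof}

\subsection{The formal solution}
Let $\I$ be the ideal sheaf of $C$ in $Y$. We claim that
\begin{equation}\label{e.van}
H^0(C,\I^j/\I^{j+1})=H^1(C,\I^j/\I^{j+1})=0,\qquad j\ge1 .
\end{equation}
By \eqref{e.glue}, $F^j$ trivializes the pull-back of the line bundle $\I^j/\I^{j+1}$ to
the normalization $\PP^1$. So the bundle has degree zero, and each section has the form
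$bF^j$ with $b\in\C$. Near the cusp this section is $b(1-\theta)^{-6j}(p^3-q^2)^j$. The
coefficient must lie in $\C\{\theta^2,\theta^3\}$, which forces $b=0$. Since $C$ has
arithmetic genus one, the Riemann--Roch theorem gives \eqref{e.van}.

By induction, $H^0$ and $H^1$ of $\I/\I^j$ vanish for all $j$. Hence $\I/\I^j$ has a
unique meromorphic section whose only pole lies on $\Pi$ and has principal part
$F/(1-\vartheta)$. By uniqueness these sections are compatible. They define a formal
meromorphic function $\hat h$ on $Y$ along $C$.

By Lemma~\ref{l.Phi}(ii), $\gamma=g-\hat h\circ\Phi$ is a formal function on $\tilde V$
along $\Lambda$ without poles. Write it as $\sum\gamma_{ij}(\theta)x^iu^j$ with entire
coefficients. Regularity at $\theta=\infty$ means that $\gamma_{ij}$ is a polynomial of
degree at most $i$. Thus $\gamma\in\C[[x,s,u]]$. At the cusp, $\hat h$ is a formal power
series in $(p,q)$. Since $Dp=Dq=0$, we obtain $D\gamma=Dg=\psi$.

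\subsection{There is no convergent solution}\label{s.div}
Suppose that $\gamma\in\C\{w\}$ solves \eqref{e.main}. Then $h=g-\gamma$ is meromorphic
near $\Lambda$, and $Dh=0$.

\begin{lemma}\label{l.desc}
We have $h=h_Y\circ\Phi$ for a meromorphic function $h_Y$ defined near $C$ in $Y$. Its
only pole lies on $\Pi$ and has principal part $F/(1-\vartheta)$.
\end{lemma}

\begin{proof}
It suffices to construct $h_Y$ near the image of each point of $\Lambda$. Indeed, these
germs are unique because $\Phi$ has generic rank two, and they fit together because
$\Lambda\to C$ is a homeomorphism.

Let $\theta\ne0$, and use the coordinates of Lemma~\ref{l.Phi}(i). The function $h$, or
$h-F/(1-\vartheta)$ if $\theta=1$, is holomorphic and is annihilated by
$s\partial_s-3v\partial_v$. So it is a convergent series in $1/\vartheta$ and $F=s^3v$.

At $\theta=0$ multiply the coordinates $x$ and $u$ by $(1-\theta)^{3/2}$. Then
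\eqref{e.chart} becomes
$$
p=\theta^2+x^4,\qquad q=\theta^3+x^3u .
$$
For small $\delta>0$ let $\Omega=\{|p|<2\delta^4,\ |q|<\delta^4\}$. The plane
$\{x=\delta\}$ is a double cover of $\C^2_{p,q}$, given by $\theta^2=p-\delta^4$. Its
part over $\Omega$ lies in $\{|\theta|<2\delta^2,\ |u|<\delta+8\delta^3\}$, where $h$ is
holomorphic. On this part $h=h_0(p,q)+\theta h_1(p,q)$ with $h_0,h_1$ holomorphic in
$\Omega$. At the point $(\theta,x,u)=(0,\delta,0)$ the map $\Phi$ is a submersion, so
near this point $h$ is a function of $(p,q)$. Therefore $h_1=0$, and $h=h_0\circ\Phi$
near $(0,\delta,0)$. The segment $\{(0,x,0):0\le x\le\delta\}$ is mapped into $\Omega$.
Continuing the identity along it, we get $h=h_0\circ\Phi$ near $(0,0,0)$.
\end{proof}

We now show that $h_Y$ cannot exist. Let $\wp$ be the Weierstrass function with
$\wp'^2=4\wp^3-4$, let $\Gamma$ be its lattice, and let $\zeta$ now denote its zeta
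function. Thus $\zeta(\xi+\omega)=\zeta(\xi)+\eta_\omega$ for $\omega\in\Gamma$. On
$\C_\xi\times\PP^1_y$ consider the meromorphic map $T$ given by
$$
p=\frac{\wp(\xi)}{(y+\zeta(\xi))^2},\qquad q=-\frac{\wp'(\xi)}{2(y+\zeta(\xi))^3}.
$$
It satisfies $p^3-q^2=(y+\zeta(\xi))^{-6}$ and is invariant under
\begin{equation}\label{e.per}
(\xi,y)\mapsto(\xi+\omega,\,y-\eta_\omega),\qquad\omega\in\Gamma .
\end{equation}
If $\xi\notin\Gamma$, then $T$ is holomorphic at $(\xi,\infty)$ and sends this point to
the cusp.

Near $(0,\infty)$ use the coordinates
$$
b=-\frac{2\wp(\xi)}{\wp'(\xi)}=\xi+O(\xi^7),\qquad r=\frac1{y+\zeta(\xi)-1/b}.
$$
Here $\zeta-1/b$ is holomorphic and vanishes at $\xi=0$. Since $y+\zeta=1/r+1/b$, we find
$$
\vartheta=\frac r{b+r},\qquad p=\wp b^2\,\vartheta^2,\qquad q=\wp b^2\,\vartheta^3,
\qquad F=r^6,\qquad \frac F{1-\vartheta}=r^6+\frac{r^7}b ,
$$
where $\wp b^2=1+O(\xi^6)$. Blow up the point $(0,\infty)$. Then $\vartheta$ is a
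coordinate on the exceptional curve. The formulas show that $T$ becomes a holomorphic map
to $Y$ near this curve and sends it onto $C$. By Lemma~\ref{l.desc}, the function
$h_Y\circ T-r^7/b$ is holomorphic near the exceptional curve, and hence near
$(0,\infty)$.

Consequently $A=h_Y\circ T$ is meromorphic near $\C\times\{\infty\}$ and invariant under
\eqref{e.per}. Its only poles are simple poles along $\xi\in\Gamma$, and its residue at
$\xi=0$ is $y^{-7}$. Let $L:\C\to\C$ be the real linear map with $L(\omega)=\eta_\omega$.
Since $\C/\Gamma$ is compact, $A$ is defined on $\{|y+L(\xi)|>R\}$ for some large $R$.
Fix $\omega_0\in\Gamma\setminus\{0\}$ and put
$$
E(\xi)=\frac1{2\pi i}\int_{|y+L(\xi)|=2R}A(\xi,y)\,e^{\omega_0y+\eta_{\omega_0}\xi}\,dy .
$$
Locally the contour may be kept fixed, so $E$ is meromorphic. By Legendre's relation,
$\eta_{\omega_0}\omega-\omega_0\eta_\omega\in2\pi i\mathbb Z$. So the exponential is
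invariant under \eqref{e.per}, and $E$ is an elliptic function. Modulo $\Gamma$ its only
pole is at $\xi=0$, with residue
$$
\frac1{2\pi i}\int_{|y|=2R}y^{-7}e^{\omega_0y}\,dy=\frac{\omega_0^6}{6!}\ne0 .
$$
This contradicts the residue theorem. Proposition~\ref{p.main} and Theorem~\ref{t.1}(b)
are proved.

\section{Examples and Remarks}

\begin{ex}
Let $\lambda=(1+i|z|^2)/(1-i|z|^2)$, and consider in $\C^3$ the manifolds
$$
M^\pm=\{w_1=\lambda\bar w_1,\ \ w_2=\lambda^{\pm1}\bar w_2\}.
$$
In both cases $e=1$, while the orbit of the origin is the $z$-axis and has codimension
two. So the results of \cite{MMZ,Mi1,Mi3} quoted in the introduction do not cover the
origin, but Theorem~\ref{t.2} does. The manifold $M^+$ is dicritical, with
$\varphi=w_2/w_1$. The manifold $M^-$ is nondicritical, with $\varphi=w_1w_2$. Every real
formal series $a$ with $a(0)\ne0$ gives the formal automorphism
$(z,\,a(w_1w_2)w_1,\,w_2)$ of $M^-$. Thus approximation cannot be replaced by convergence
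in Theorem~\ref{t.2}. $\diamond$
\end{ex}

\begin{rem}
The functions $p$ and $q$ are real on $M_0$, and the Levi form of $M_0$ is not
identically zero. Hence $e(M_0)=2$. If the conclusion of Theorem~\ref{t.2} held for
$M_0$, even with convergent maps in place of algebraic ones, the last argument of
Section~4 would make $M_0$ and $M_1$ biholomorphically equivalent. So Theorem~\ref{t.2}
fails for $e=2$.
\end{rem}

\begin{rem}
The quotient of $\C\times\PP^1$ by \eqref{e.per} is Serre's surface, in which the
complement of the curve $\{y=\infty\}$ is biholomorphic to $\C^*\times\C^*$. The
exponential in the definition of $E$ is a character of this group. That a curve of
self-intersection zero may carry many formal meromorphic functions but few convergent
ones is familiar from the work of Hironaka and Matsumura \cite{HM} and of Ueda \cite{Ue}.
What is needed here in addition is to sweep out such a curve by the leaves through a
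single smooth point. This is the purpose of \eqref{e.pqg}. The shape of $p$ and $q$ was
suggested by the invariants of the derivation that Daigle and Freudenburg \cite{DF} used
for Hilbert's fourteenth problem.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BER} M.~S. Baouendi, P. Ebenfelt, L.~P. Rothschild, {\it Algebraicity of
holomorphic mappings between real algebraic sets in $\C^n$}, Acta Math. {\bf 177} (1996),
225--273.

\bibitem{BMR} M.~S. Baouendi, N. Mir, L.~P. Rothschild, {\it Reflection ideals and
mappings between generic submanifolds in complex space}, J. Geom. Anal. {\bf 12} (2002),
543--580.

\bibitem{BRZ} M.~S. Baouendi, L.~P. Rothschild, D. Zaitsev, {\it Equivalences of real
submanifolds in complex space}, J. Differential Geom. {\bf 59} (2001), 301--351.

\bibitem{CM} D. Cerveau, J.-F. Mattei, {\it Formes int\'egrables holomorphes
singuli\`eres}, Ast\'erisque {\bf 97} (1982).

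\bibitem{DF} D. Daigle, G. Freudenburg, {\it A counterexample to Hilbert's fourteenth
problem in dimension $5$}, J. Algebra {\bf 221} (1999), 528--535.

\bibitem{Ha} R. Hartshorne, {\it Ample subvarieties of algebraic varieties}, Lecture
Notes in Math. {\bf 156}, Springer, 1970.

\bibitem{HM} H. Hironaka, H. Matsumura, {\it Formal functions and formal embeddings},
J. Math. Soc. Japan {\bf 20} (1968), 52--82.

\bibitem{KLS} I. Kossovskiy, B. Lamel, L. Stolovitch, {\it Equivalence of
three-dimensional Cauchy--Riemann manifolds and multisummability theory}, Adv. Math.
{\bf 397} (2022).

\bibitem{KS} I. Kossovskiy, R. Shafikov, {\it Divergent CR-equivalences and meromorphic
differential equations}, J. Eur. Math. Soc. {\bf 18} (2016), 2785--2819.

\bibitem{LM} B. Lamel, N. Mir, {\it Holomorphic versus algebraic equivalence for
deformations of real-algebraic Cauchy--Riemann manifolds}, Comm. Anal. Geom. {\bf 18}
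(2010), 891--925.

\bibitem{Le} J. Lebl, {\it Nowhere minimal CR submanifolds and Levi-flat hypersurfaces},
J. Geom. Anal. {\bf 17} (2007), 321--341.

\bibitem{MM} J.-F. Mattei, R. Moussu, {\it Holonomie et int\'egrales premi\`eres}, Ann.
Sci. \'Ecole Norm. Sup. (4) {\bf 13} (1980), 469--523.

\bibitem{MMZ} F. Meylan, N. Mir, D. Zaitsev, {\it Approximation and convergence of formal
CR-mappings}, Int. Math. Res. Not. 2003, no.~4, 211--242.

\bibitem{Mi1} N. Mir, {\it Algebraic approximation in CR geometry}, J. Math. Pures Appl.
{\bf 98} (2012), 72--88.

\bibitem{Mi2} N. Mir, {\it Artin's approximation theorems and Cauchy--Riemann geometry},
Methods Appl. Anal. {\bf 21} (2014), 481--502.

\bibitem{Mi3} N. Mir, {\it On Artin approximation for formal CR mappings}, Math. Res.
Lett. {\bf 23} (2016), 221--244.

\bibitem{Po} D. Popescu, {\it General N\'eron desingularization and approximation},
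Nagoya Math. J. {\bf 104} (1986), 85--115.

\bibitem{Ro} G. Rond, {\it Real algebraic surfaces biholomorphically equivalent but not
algebraically equivalent}, arXiv:2503.08957.

\bibitem{SS} R. Shafikov, A. Sukhov, {\it Germs of singular Levi-flat hypersurfaces and
holomorphic foliations}, Comment. Math. Helv. {\bf 90} (2015), 479--502.

\bibitem{Ue} T. Ueda, {\it On the neighborhood of a compact complex curve with
topologically trivial normal bundle}, J. Math. Kyoto Univ. {\bf 22} (1983), 583--607.

\end{thebibliography}

\end{document}
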